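# An interval of exponents for the simultaneous approximation of a number and its square

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform exponent of simultaneous rational approximation to a transcendental real number and its square lies between $1/2$ and $1/\gamma\simeq0.618$, where $\gamma$ is the golden ratio. D. Roy showed that the upper bound is attained, and later that the exponents are dense in this range. We prove that every value in $[1/2,1/\sqrt3]$, and slightly beyond, is attained by uncountably many numbers.

## 1. Introduction

Given a real number $\xi$, an exponent $\lambda>0$ and a bound $X\ge1$, consider the system

$$0<x_0\le X,\qquad |x_0\xi-x_1|\le X^{-\lambda},\qquad |x_0\xi^2-x_2|\le X^{-\lambda}.\tag{1.1}$$

Let $\hat\lambda(\xi)$ be the supremum of the $\lambda$ for which (1.1) has an integer solution for every large $X$. The *spectrum* is the set of values of $\hat\lambda$ at the numbers with $[\mathbf Q(\xi):\mathbf Q]>2$. The closest earlier results are the following.

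(1) The spectrum is contained in $[1/2,1/\gamma]$, where $\gamma=(1+\sqrt5)/2$, by the box principle and a theorem of Davenport and Schmidt [5]. Almost every $\xi$ has exponent $1/2$.

(2) Roy [15] proved that $1/\gamma$ belongs to the spectrum, by means of Fibonacci continued fractions. His extremal numbers form a countable set.

(3) Bugeaud and Laurent [3] obtained an uncountable, nowhere dense set of exponents from Sturmian continued fractions. Fischler [6] studied more general recurrences of palindromes.

(4) Using matrices of growing determinant, Roy [16] showed that the spectrum is dense in $[1/2,1/\gamma]$. Poëls [14] combined this construction with the Sturmian one, and recorded the problem of describing the spectrum.

These results do not provide an interval of exponents. We obtain one that covers almost two thirds of the possible range.

THEOREM 1.1. – *There is a constant $\lambda_0>1/\sqrt3\simeq0.577$ such that, for every $\lambda\in[1/2,\lambda_0)$, uncountably many transcendental real numbers $\xi$ satisfy $\hat\lambda(\xi)=\lambda$.*

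As in [14], our numbers are directed by an infinite word and satisfy $1/(1-\hat\lambda)=1+(1-\delta)\tau$. Here $\delta$ depends on the word read forwards, and $\tau$ on certain factors read backwards. Prescribing $\hat\lambda$ thus amounts to making two Cantor sets meet.

In §2 we add to the Sturmian recurrences a further step, which a congruence makes affordable. In §3 we show that two Cantor sets, once suitably positioned with accuracy $\rho^\eta$, come within $\rho$ of each other, however small $\eta$ is. In §4 the new step converts this proximity into a still more accurate positioning, and the process is iterated.

## 2. Sequences of symmetric matrices

We identify $(x_0,x_1,x_2)$ with $\begin{pmatrix}x_0&x_1\\x_1&x_2\end{pmatrix}$. Fix positive integers $m_1,m_2$ and put

$$S=\begin{pmatrix}5&2\\2&1\end{pmatrix},\quad W_0=S^{m_1}\begin{pmatrix}1&0\\0&4^{m_2}\end{pmatrix}S^{m_1},\quad V_0=S^{2m_1},\quad \mathbf y_0=\mathrm{Id}.$$

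A *product* is a non-empty word in $W_0,V_0$. The four entries of a product are comparable, so $\|AB\|\asymp\|A\|\|B\|$ for products $A,B$. A product of length $\ell$ maps the positive quadrant onto a cone of angle $O(e^{-c\ell})$. All these constants are absolute. The determinant of a product is a power of $4$. Modulo $2$, the product is $\mathrm{diag}(1,0)$ if $W_0$ occurs in it, and $\mathrm{Id}$ otherwise.

Let the letters $1,2,*$ act on triples of matrices by

$$s:(W,V,\mathbf y)\mapsto(V,\,V^sW,\,V^s\mathbf y)\quad(s=1,2),\qquad *:(W,V,\mathbf y)\mapsto(V,\,VW^2V^{-1}W^2,\,V\mathbf y).$$

If $\mathbf y,W\mathbf y,V\mathbf y$ are symmetric, then so is $P\mathbf y$ for every palindrome $P$ in $W^{\pm1},V^{\pm1}$. Each letter therefore preserves this property.

A word is *admissible* if each $*$ in it is preceded and followed by $L_0$ letters $1$, where $L_0\ge3$ is fixed below. Let $s_1s_2\cdots$ be an infinite admissible word, and let $(W_i,V_i,\mathbf y_i)$ be the triple obtained after $i$ letters. Just before a $*$ we have $W=UT$ and $V=UTU$, where $(T,U)$ is the pair two steps earlier. Hence

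$$W^2=VT,\qquad VW^2V^{-1}W^2=V^2T^2.\tag{2.1}$$

So for $i\ge1$ all three matrices are products, and $W_i$ is a prefix of $V_i$. Their lengths $(p_i,q_i,n_i)$ start from $(1,1,0)$ and obey

$$s:(p,q,n)\mapsto(q,\,p+sq,\,n+sq),\qquad *:(p,q,n)\mapsto(q,\,4p,\,n+q).\tag{2.2}$$

The quantity $\Delta=p+q-n$ is unchanged by $1$ and $2$, while $*$ adds $3p-q$ to it. Put

$$M_s=\begin{pmatrix}0&1\\1&s\end{pmatrix},\qquad M_*=\begin{pmatrix}0&1\\4&0\end{pmatrix},\qquad M_{s_1\cdots s_i}=M_{s_i}\cdots M_{s_1}.$$

These matrices act on the column $(p,q)$, and on $x=p/q$ as Möbius maps. Let $E_2$ be the set of irrationals in $(0,1)$ whose partial quotients are $1$ or $2$. Its least element is $[0,2,1,2,1,\dots]=(\sqrt3-1)/2$.

Set $\tau_i=n_i/q_i$ if $s_i\ne*$, and $\tau_i=4n_i/(3q_i)$ if $s_i=*$. Fix $k\ge1$, and call $i$ *critical* if $s_1\cdots s_i$ ends with $(12)^k$.

LEMMA 2.1. – *If $L_0$ is large in terms of $k$, there are constants $\tau_-<\tau_+<7/5$, depending only on $k$, such that for large $i$ we have $\tau_i\le\tau_-$ if $i$ is critical, and $\tau_i\ge\tau_+$ otherwise.*

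*Proof.* By induction, $1/3\le x\le1$ and $0\le\Delta/q\le2$. Each letter $1$ or $2$ multiplies $q$ by at least $4/3$. Suppose that there is no $*$ among the last $L_0$ letters. Then $\tau_i-1=x-\Delta/q$ is as close as we wish to an element of $E_2$ whose partial quotients begin with $s_i,\dots,s_{i-L_0+1}$. The elements of $E_2$ beginning with $(2,1)^k$ are less than $2/5$, and they lie to the left of all the others, at a positive distance. This settles such indices.

Just before a $*$, the point $(p:q:n)$ is close to $(1:\gamma:\gamma^2)$. From that point, the letters $*,1,1,\dots$ give $\tau_i=1.41\ldots,\ 1.46\ldots,\ 1.44\ldots$, and then values above $3/2$. So $\tau_i>7/5$ at the remaining indices. □

Let $\varrho$ denote the spectral radius. For $v=s_1\cdots s_i$, define

$$\mathbf a(v)=\mathbf a_i=M_v^{-1}\binom{\log\varrho(W_i)}{\log\varrho(V_i)},\qquad \mathbf d=\binom{m_2\log4}{0}=M_v^{-1}\binom{\log\det W_i}{\log\det V_i}.$$

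LEMMA 2.2. – *For $i'\ge i\ge0$ we have $|\mathbf a_{i'}-\mathbf a_i|\ll e^{-cq_i}$, with absolute constants.*

*Proof.* Let $A,B$ be products with a common prefix of length $\ell$. Both preserve the cone which is the image of the quadrant by this prefix. On that cone, $\log(\|Ae\|/\|e\|)=\log\varrho(A)+O(e^{-c\ell})$, and likewise for $B$. Hence

$$\log\varrho(AB)=\log\varrho(A)+\log\varrho(B)+O(e^{-c\ell}).$$

Apply this to $V^sW$ and to (2.1), where $\ell\gg q_i$ if $i\ge1$. We get $|\mathbf a_{i+1}-\mathbf a_i|\ll q_ie^{-cq_i}$, and it remains to sum and decrease $c$. □

Put $\mathbf a_\infty=\lim\mathbf a_i$. The images of the quadrant by $M_{s_1\cdots s_i}^{T}$ shrink to a ray, spanned by a vector $(\theta,1)$. Since $\mathbf y_{i+1}$ is $V_i\mathbf y_i$ or $V_i^2\mathbf y_i$, there is $\chi>0$ such that

$$\log\|V_i\|\sim\chi q_i,\quad \log\|\mathbf y_i\|\sim\chi n_i,\quad \log\det\mathbf y_i\sim\delta\chi n_i,\qquad \delta=\frac{(\theta,1)\,\mathbf d}{(\theta,1)\,\mathbf a_\infty}.\tag{2.3}$$

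Let $c_i$ be the largest integer modulo which $V_i$ is a scalar matrix. It is odd for $i\ge1$. If $s_i=*$, then $c_i$ is divisible by the odd integer $\operatorname{tr}W_{i-1}$, because $W^2$ is scalar modulo $\operatorname{tr}W$. This explains the factor $4/3$ in $\tau_i$.

We also need an upper bound for $c_i$. The idea of pulling a subvariety back along an orbit is used for a similar purpose by Matsuzawa [10].

LEMMA 2.3. – *Let $u$ be a finite admissible word and let $\varepsilon>0$. If $L$ is large enough in terms of $u,\varepsilon,m_1,m_2$, then $\log c_i\le\varepsilon q_i$ whenever $s_1\cdots s_i$ ends with $1^L*1^Lu$.*

*Proof.* Divide each matrix by the square root of its determinant, so that it lies in $\mathrm{SL}_2(\mathbf Z[1/2])$. The letters act on $(x,y,z)=(\operatorname{tr}W,\operatorname{tr}V,\operatorname{tr}VW)$ by polynomial maps over $\mathbf Z$. Put

$$\kappa=\operatorname{tr}(WVW^{-1}V^{-1})-2=x^2+y^2+z^2-xyz-4 .$$

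A change of basis of the free group, such as the letter $1$ or $2$, acts by a polynomial automorphism preserving $\kappa$. The squaring $(W,V)\mapsto(W^2,V)$ acts by $(x,y,z)\mapsto(x^2-2,\,y,\,xz-y)$. It multiplies $\kappa$ by $x^2$ and has finite fibres on $x\ne0$. With $T=V^{-1}W^2$, the letter $*$ is the composite

$$(W,V)\mapsto(W^2,V)\mapsto(T,V)\mapsto(T^2,V)\mapsto(V,V^2T^2).$$

Let $y_u,\kappa_u\in\mathbf Z[x,y,z]$ give the values of $y,\kappa$ after $u$. We claim that the complex locus $y_u^2=4$, $\kappa_u=0$, $\kappa\ne0$ has dimension at most one. At a point of it, consider the first squaring that makes $\kappa$ vanish. The matrix being squared has trace zero, so its square is $-\mathrm{Id}$. By (2.2), the last matrix produced by $u$ is then $\pm V^b$, where $b\ge1$ is bounded in terms of $u$. Thus $\operatorname{tr}V$ lies in a finite set. At this stage the triple of traces is therefore on one of finitely many lines, and the preceding maps have finite fibres. This proves the claim.

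Consequently $\mathbf Q[x,y,z]/(y_u^2-4,\kappa_u)$, tensored with $\mathbf Q(\kappa)$ over $\mathbf Q[\kappa]$, has finite dimension $N$ over $\mathbf Q(\kappa)$. Fix $\ell<L$, and let $t\in\mathbf Z[x,y,z]$ give the value of $y$ when $\ell$ letters $1$ are undone. There is a non-zero integer polynomial $P$, of degree at most $N$ in its first variable, such that $P(t,\kappa)$ lies in the ideal $(y_u^2-4,\kappa_u)$ of $\mathbf Z[x,y,z]$. Evaluating at the start of $u$, we find that $c_i$ divides the numerator of $P(t,\kappa)$.

Let $q\le q_i$ be the length of $V$ at the start of $u$, and let $h$ be the logarithmic height. Then $h(t)\asymp\log|t|\asymp\gamma^{-\ell}q$. Since $\kappa$ is constant along $1^L$, we have $h(\kappa)\ll\gamma^{-L}q$. Moreover $|\kappa|\to\infty$ with $L$. Indeed, $\kappa\ne0$ initially, since $W_0,V_0$ are symmetric and do not commute. Each squaring multiplies $\kappa$ by at least $4$, and the displayed $*$ multiplies it by a factor tending to infinity.

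For large $L$ it follows that $P(\cdot,\kappa)\ne0$, and that $t$ is too large to be one of its roots. Hence $\log c_i\le\big(O(N\gamma^{-\ell})+O_\ell(\gamma^{-L})\big)q$. Choose $\ell$, and then $L$. □

As $\mathbf y_{i+1}$ is $\mathbf y_iV_i^{T}$ or $\mathbf y_i(V_i^{T})^2$, the images of the quadrant by the $\mathbf y_i$ shrink to a ray. Let $(1,\xi)$ span it, and write $Y_i=\|\mathbf y_i\|$.

PROPOSITION 2.4. – *Suppose that there are infinitely many critical indices, and that $\tau_i\to\tau$ and $\log c_i=o(q_i)$ along them. If $w=1+(1-\delta)\tau>2$, then $\hat\lambda(\xi)=1-1/w$.*

*Moreover, if $1<w'<1+(1-\delta)\tau_+$ and $i$ is large and not critical, then (1.1) is solvable with $\lambda=1-1/w'$ for every $X\in[Y_i,Y_{i+1}]$.*

*Proof.* Note that $1<\tau<7/5$ and $\delta<2/7$. Put $\mathcal L(\mathbf x)=\max(|x_0\xi-x_1|,|x_0\xi^2-x_2|)$. The vector $(1,\xi)$ is the image by $\mathbf y_i$ of a vector with comparable positive coordinates. Hence

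$$\mathcal L_i:=\mathcal L(\mathbf y_i)\asymp\det(\mathbf y_i)/Y_i=Y_i^{\delta-1+o(1)}.$$

The linear form $\mathbf x\mapsto(V_i\mathbf x)_{12}-(V_i\mathbf x)_{21}$ vanishes at $\mathbf y_i$ and $\mathbf y_{i+1}$, and its content is $c_i$. Let $P_i$ be the corresponding primitive form, of norm $H_i\asymp\|V_i\|/c_i$. By (2.3) and the divisibility noted above,

$$\mathcal L_i\le H_i^{-(1-\delta)\tau_i+o(1)},$$

with equality along the critical indices.

Let $1<w'<12/5$, suppose that $\mathcal L_i\le H_i^{1-w'}$, and take $X\in[Y_i,Y_{i+1}]$. If $X\le H_i^{w'}$, then $\mathcal L_i\le X^{-1+1/w'}$. Otherwise, Minkowski's theorem in the plane $P_i=0$ gives a non-zero integer point $\mathbf x$ with $|x_0|\le X$, within $O(H_i/X)$ of the line $\mathbf R\mathbf y_{i+1}$. It satisfies $\mathcal L(\mathbf x)\ll H_i/X+\mathcal L_{i+1}\ll X^{-1+1/w'}$. A slight change of $w'$ absorbs the constant. With Lemma 2.1, this proves $\hat\lambda(\xi)\ge1-1/w$ and the second assertion.

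Now let $i$ be large and critical. Put $X=\varepsilon H_i/\mathcal L_i=H_i^{w+o(1)}$, with a small constant $\varepsilon>0$. Suppose that an integer point satisfies $0<x_0\le X$ and $\mathcal L(\mathbf x)<\mathcal L_i$. Since $|P_i(1,\xi,\xi^2)|\ll H_i\mathcal L_{i+1}/Y_{i+1}$ and $Y_{i+1}\gg H_iY_i$, we have

$$|P_i(\mathbf x)|\ll H_i\mathcal L_i+H_i/Y_i=o(1).$$

Thus $P_i(\mathbf x)=0$, and $\mathbf x\wedge\mathbf y_i$ is an integer multiple of $P_i$. Its norm is $O(X\mathcal L_i+Y_i\mathcal L_i)$, which is less than $H_i$, so it vanishes. As $\mathbf y_i$ is primitive, $\mathbf x$ is an integer multiple of $\mathbf y_i$, contradicting $\mathcal L(\mathbf x)<\mathcal L_i$. Hence $\hat\lambda(\xi)\le1-1/w$. □

## 3. Near intersections of Cantor sets

The maps $M_1,M_2$ send $I=[1/3,3/4]$ onto disjoint subintervals of $I$. For an even integer $N_0\ge4$, let $\mathcal B_0$ be the set of words $11a$ with $a\in\{1,2\}^{N_0}$. Let $\mathcal B$ be obtained by removing the two words $b$ for which $M_b^TI$ is leftmost or rightmost.

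The $M_b$ with $b\in\mathcal B$ generate a semigroup $\Gamma\subset\mathrm{SL}_2(\mathbf Z)$. Let $K^-,K^+\subset E_2$ be the limit sets of $\Gamma$ and $\Gamma^T$. They have the same dimension $d<1$, namely the critical exponent of $\sum_{g\in\Gamma}\|g\|^{-2d}$. Good [7] proved that $\dim E_2>1/2$, so $\sum_{b\in\mathcal B}\|M_b\|^{-1}\to\infty$ with $N_0$. We may thus fix $N_0$ so that

$$\sigma=2d-1>0 .$$

Let $\mathcal M$ be the set of non-constant functions $(a_1x+a_2)/(a_3x+a_4)$ with $a_3,a_4\ge0$. They have uniformly bounded distortion on $I$.

PROPOSITION 3.1. – *Let $\eta>0$ and a sign be given. For every small $\rho>0$ there are $x_0,\theta_0\in I$, and a number $c$ of that sign with $|c|\asymp1$, having the following property. If $\phi,\psi\in\mathcal M$ satisfy*

$$|\phi(x_0)-\psi(\theta_0)|\le\rho^\eta|\phi'(x_0)|,\qquad |\psi'(\theta_0)/\phi'(x_0)-c|\le\rho^\eta,$$

*then $\operatorname{dist}(\phi(K^-),\psi(K^+))\le\rho\,|\phi'(x_0)|$.*

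For Cantor sets whose dimensions add up to more than one, Moreira and Yoccoz [12] obtain stable intersections generically, and Algom, Rodriguez Hertz and Wang [1] obtain sums of positive measure. Our proof uses the renormalization of [12] together with two lemmas.

Let $G$ be the set of real $2\times2$ matrices of determinant $+1$ or $-1$, according to the given sign, with its Haar measure. For $z=(x,\theta)$ write $A[z]=(x,1)A(\theta,1)^T$. Let $\mu$ be the product of the normalized $d$-dimensional Hausdorff measures on $K=K^-\times K^+$. It gives mass $O(\rho^{2d})$ to balls of radius $\rho$.

Choose a set $\mathcal W(\rho)$ of pairs $g=(g_1,g_2)\in\Gamma\times\Gamma^T$ with $\|g_1\|^2\asymp\|g_2\|^2\asymp1/\rho$, such that the rectangles $gK$ partition $K$. Write $Ag=g_1^TAg_2$. Then $|(Ag)[z]|\asymp|A[gz]|/\rho$ on $I^2$. Say that $g$ is *near* $A$ if $|A[z]|\le\rho$ for some $z\in gK$. In that case $Ag$ is bounded whenever $A$ is. For $0<\rho\le1$, put

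$$k_\rho(t)=\frac{\rho}{\rho^2+t^2},\qquad F_\rho(A)=\int k_\rho(A[z])\,d\mu(z),\qquad F^*_\rho(A)=F_\rho(A^{-1}).$$

These functions change by a bounded factor when $A$ moves by $O(\rho)$.

For $g\in\mathcal W(\rho)$, the contribution of $gK$ to $F_{\rho\rho'}(A)$ is $\asymp\rho^\sigma F_{\rho'}(Ag)$. Those $g$ which are not near $A$ contribute at most $2\rho'F_\rho(A)$ in all. Moreover $(Ag^{-1})^{-1}=A^{-1}\tilde g$ with $\tilde g=(g_2^T,g_1^T)$, and the rectangles $\tilde gK$ have bounded overlap. Therefore

$$F_{\rho\rho'}(A)\ll\rho^\sigma\sum_{g\text{ near }A}F_{\rho'}(Ag)+\rho'F_\rho(A),\tag{3.1}$$

$$\rho^\sigma\sum_{g\in\mathcal W(\rho)}F^*_{\rho'}(Ag^{-1})\ll F^*_{\rho\rho'}(A).\tag{3.2}$$

The first lemma is the classical $L^2$ argument for projections (see [11]).

LEMMA 3.2. – *On a bounded subset of $G$, the following hold uniformly in $\rho$.*

*(1) For $\rho'\le\rho$ there is a function $e\ge0$ with $\int e^2\ll\rho^\sigma$ such that $F_\rho\ll F_{\rho'}+e$ and $F_{\rho'}\ll F_\rho+e$.*

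*(2) For every measurable set $\mathcal E$, we have $\int_{\mathcal E}F_\rho^2\ll|\mathcal E|^{\sigma/3}$.*

*(3) The function $E_{\rho,b}(A)=\iint_{|z-z'|\le b}k_\rho(A[z])k_\rho(A[z'])\,d\mu\,d\mu$ has integral $O(b^\sigma)$.*

*Proof.* For an arbitrary matrix write $A[z]=t+\omega\cdot(x\theta,x,\theta)$. We integrate over $t\in\mathbf R$ and over $\omega$ in a ball of $\mathbf R^3$. The image $m$ of $\mu$ by $z\mapsto(x\theta,x,\theta)$ satisfies the same bound on balls as $\mu$, so $\int|\hat m(y\omega)|^2d\omega\ll|y|^{-2d}$. Plancherel's formula in $t$ gives

$$\iint|F_\rho-F_{\rho'}|^2\,dt\,d\omega\ll\int\min(1,\rho^2y^2)\,|y|^{-2d}\,dy\ll\rho^\sigma .$$

Since $F_\rho(aA)\asymp F_\rho(A)$ for $1\le a\le2$, assertion (1) holds with $e(A)=\int_1^2|F_\rho-F_{\rho'}|(aA)\,da$.

For (2) we may assume that $b=|\mathcal E|^{1/3}\le1$. If $\rho\ge b$, use $F_\rho\le1/b$. Otherwise compare $F_\rho$ with $F_b$ by (1).

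For (3), we have $\iint k_\rho(A[z])k_\rho(A[z'])\,dt\,d\omega\ll|z-z'|^{-1}$. Integrate over $z,z'$ and use the same dilation. □

The second lemma is a form of the subcritical multislicing inequality of Bénard and He [2].

LEMMA 3.3. – *Let $0<r<1$, and let $g_1,g_2,g_3\in\mathrm{SL}_2(\mathbf R)$ have norm $\asymp r^{-1/2}$. Suppose that their first columns have norm $\asymp r^{-1/2}$ and span lines at mutual angles $\gg r^\varepsilon$. Put $P_j=\{X\in\mathfrak{sl}_2(\mathbf R):\|g_j^{-1}Xg_j\|\le\rho\}$. Let $\nu$ be a finitely supported measure such that $\nu(B)\le C_l|B|$ for all balls $B$ of radius $\rho r^{l+6\varepsilon}$, for $l=-1,0,1$. Then every finite set $\mathcal X$ satisfies*

$$\nu(\mathcal X)^3\ll C_{-1}C_0C_1\prod_{j=1}^3|\mathcal X+P_j| .$$

*Proof.* There is a matrix $g_0$, of determinant $\pm1$ and norm $O(r^{-3\varepsilon/2})$, which maps three fixed lines to the three given ones. Then $g_j=g_0O_j\,\mathrm{diag}(r^{-1/2},r^{1/2})\,b_j$, where the $O_j$ are fixed rotations and $\|b_j\|\ll r^{-3\varepsilon/2}$.

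Conjugate by $g_0$, which preserves volume, and put $\rho_1=\rho r^{3\varepsilon}$. Cubes of side $\rho_1r^l$ now have mass $O(C_l\rho_1^3r^{3l})$. The set $P_j$ contains a box of sides $\asymp\rho_1/r,\ \rho_1,\ \rho_1r$, adapted to the flag $\mathbf Re_j\subset\ker\ell_j$. Here $e_j$ is the nilpotent matrix attached to the $j$-th fixed line, and $\ell_j(X)=\operatorname{tr}(e_jX)$. The $e_j$ form a basis, and so do the $\ell_j$.

Let $X$ be distributed according to the normalized restriction of $\nu$ to $\mathcal X$. Let $X_l$ be its discretization at scale $\rho_1r^l$, and let $\mathrm H_l$ be the entropy of $X_l$. Let $U_j$ be $X$ modulo $\mathbf Re_j$ at scale $\rho_1$, and let $U'_j$ be $\ell_j(X)$ at scale $\rho_1r$. Up to bounded errors,

$$\log\big(|\mathcal X+P_j|/\rho_1^3\big)\ \ge\ \mathrm H(X_{-1},U_j,U'_j)\ \ge\ \mathrm H_{-1}+\mathrm H(U_j|X_{-1})+\mathrm H(U'_j|X_0).$$

Shearer's inequality gives $\sum_j\mathrm H(U_j|X_{-1})\ge2(\mathrm H_0-\mathrm H_{-1})-O(1)$. Subadditivity gives $\sum_j\mathrm H(U'_j|X_0)\ge\mathrm H_1-\mathrm H_0-O(1)$. The sum over $j$ is thus at least $\mathrm H_{-1}+\mathrm H_0+\mathrm H_1-O(1)$. Finally, $\mathrm H_l\ge\log\big(\nu(\mathcal X)/(C_l\rho_1^3r^{3l})\big)-O(1)$. □

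*Proof of Proposition 3.1.* Choose $\beta\le\eta/10$ with $1/\beta$ a positive integer, and put $\varepsilon=\beta/12$ and $a=\varepsilon\sigma/8$. For a large even integer $T$, put $n=T/(2\beta)$ and

$$D_i(t)=e^{i\beta^2-3\beta T/4}\cosh\beta(t-3).$$

If $T$ is large enough, then for all $t$ and for $0\le i\le n$,

$$D_0(t)\ge3(t-T),\qquad D_i(3)<a\sigma/6,\qquad \frac13\sum_{l=-1}^1D_i(t+l+\beta/2)\le D_{i+1}(t).\tag{3.3}$$

Define $r$ by $r^{4T}=\rho^\eta$. From now on constants may depend on $\beta$ and $T$, but not on $r$. Write

$$f=F_r,\qquad h=1+F_r^*,\qquad h^*=h+F^*_{r^2}.$$

*Step 1: the initial measure.* Take a ball $\Omega_0\subset G$ so large that $\int_{\Omega_0}F_b\gg1$ for all $b\le1$. Let $\Omega$ be the bounded set of all $Ag$ with $A\in\Omega_0$ and $g\in\mathcal W(r^{2T})$ near $A$. Integrate (3.1), change variables, and apply (3.2) with $\rho'=1$. This gives $\int_\Omega fF^*_{r^{2T}}\gg1$. By Lemma 3.2(2) we get $\int_\Omega f^2\gg1$. The same lemma shows that $f^2$ is uniformly integrable, so $\int_\Omega f\gg1$.

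We claim that there is $N\in\Omega$ such that

$$\min_{z\in K}|A[z]|\le r^{n-1}\qquad\text{for every }A\in G\text{ with }\|A-N\|\le r^T.\tag{3.4}$$

Suppose not. Take a maximal $3r^T$-separated subset of $\Omega$. Within $r^T$ of each of its points, place a mass $r^{3T}$ at a matrix violating the inequality in (3.4). Call this measure $\nu_0$.

We shall construct measures $\nu_1,\dots,\nu_n$ on bounded sets, with $\nu_{i+1}$ carried by points $Ag$ such that $A\in\operatorname{supp}\nu_i$ and $g\in\mathcal W(r)$. They will satisfy

$$\int f\,d\nu_i\gg1,\qquad \nu_i\big(B(N,r^t)\big)\ll h^*(N)\,r^{3t-D_i(t)}\tag{3.5}$$

for all $N\in G$ and all $t\in\frac\beta2\mathbf Z$ with $3\le t\le3+2(n-i)$. The second bound then extends to $2\le t\le3$ by covering, since $D_i$ is least at $3$. By (3.3), the measure $\nu_0$ satisfies (3.5). If $\nu_n\ne0$, then some atom $A$ of $\nu_0$ has $\min_K|A[z]|\ll r^n$, which is the desired contradiction.

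*Step 2: removal of bad cells.* Assume (3.5) for some $i<n$. Partition a bounded region containing the support into cells $Q$ comparable to balls of radius $r^2$, and choose $A_Q\in Q$. Call $Q$ *good* if, at $A_Q$ and with suitable fixed constants,

$$f\ge r^a,\qquad F_{r^2}\gg f,\qquad h^*\ll h,\qquad E_{r^2,\,r^{\varepsilon/2}}\le r^{3a}.$$

All these functions vary by a bounded factor on a cell. The integral of $fh^*$ over the cells failing the first condition is $O(r^a)$. By Lemma 3.2, the other bad cells have total volume $O(r^a)$, and the integral of $fh^*$ over them is $O(r^{a\sigma/6})$. Since $\nu_i(Q)\ll h^*(A_Q)|Q|r^{-D_i(3)}$, the bad cells contribute $o(1)$ to $\int f\,d\nu_i$.

Let $Q$ be good. On the $g\in\mathcal W(r)$ near $A_Q$, consider the probability $\mathbf P_Q$ proportional to $f(A_Qg)$. By (3.1),

$$r^\sigma\sum_{g\text{ near }A_Q}f(A_Qg)\gg f(A_Q)\ge r^a.\tag{3.6}$$

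The rectangles $gK$ lie within $O(r)$ of the graph of a Lipschitz function of $\theta$. So if two of them have $\theta$-projections within $r^\varepsilon$, their union has diameter at most $r^{\varepsilon/2}$. For two independent choices of $g$, this has probability $O(r^{3a}/r^{2a})=O(r^a)$.

*Step 3: removal of heavy pairs.* Let $A\in Q$ and let $g$ be near $A_Q$. Let $t$ be one of the values required in (3.5) for $i+1$, and let $C$ be a large constant. Call $(A,g)$ *heavy at $t$* if

$$\nu_i\{A'\in Q:\|A'g-Ag\|\le2r^t\}>C\,h(A_Q)\,r^{3t-D_{i+1}(t)}.$$

The traceless part $X(A)$ of $A_Q^{-1}A$ is a bi-Lipschitz coordinate on $Q$, and

$$A'g-Ag=(A_Qg)\,g_2^{-1}A_Q^{-1}(A'-A)\,g_2 .$$

Hence $\|A'g-Ag\|\le2r^t$ implies that $X(A')-X(A)$ lies in a set $P=\{X:\|g_2^{-1}Xg_2\|\le C'r^t\}$, of volume $\asymp r^{3t}$. By a packing argument, the coordinates of the atoms that are heavy for $g$ form a set $\mathcal X$ with

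$$|\mathcal X+P|\ll\frac{\nu_i(Q)\,r^{D_{i+1}(t)}}{C\,h(A_Q)}.$$

Take three elements $g$ whose $\theta$-projections are $r^\varepsilon$-separated. Lemma 3.3 applies with $C_l\ll h(A_Q)r^{-D_i(t+l+\beta/2)}$. By (3.3), the atoms that are heavy for all three have mass $O(\nu_i(Q)/C)$. Averaging over triples, we obtain

$$\int_Q\mathbf P_Q\{g:(A,g)\text{ is heavy at }t\}^3\,d\nu_i(A)\ll(C^{-1}+r^a)\,\nu_i(Q).$$

Only boundedly many $t$ occur. For $C$ large, the pairs that are heavy at no $t$ therefore carry at least half of the measure $\nu_i|_Q\times\mathbf P_Q$. For each such pair, in each good cell, place the mass $r^\sigma\nu_i(\{A\})$ at $Ag$. This defines $\nu_{i+1}$.

As $\|Ag-A_Qg\|\ll r$, inequality (3.6) gives $\int f\,d\nu_{i+1}\gg1$. For fixed $g$ and $t\ge3$, the $A$ with $Ag\in B(N,r^t)$ lie within $O(r^2)$ of $Ng^{-1}$, hence in $O(1)$ cells. So

$$\nu_{i+1}\big(B(N,r^t)\big)\ll r^{3t-D_{i+1}(t)}\;r^\sigma\!\!\sum_{\|Ng^{-1}\|\ll1}\!\!h(Ng^{-1})\ll r^{3t-D_{i+1}(t)}\,h^*(N),$$

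by (3.2) with $\rho'=1$ and $\rho'=r$. This completes the induction and proves (3.4).

*Step 4: conclusion.* Write $N=A_0g$ with $A_0\in\Omega_0$ and $g\in\mathcal W(r^{2T})$ near $A_0$. Choose a zero $(x_0,\theta_0)\in I^2$ of $A_0[\cdot]$ within $O(r^{2T})$ of $gK$. With $\bar x=x-x_0$ and $\bar\theta=\theta-\theta_0$, we have

$$A_0[z]=\pm|c|^{-1/2}\big(\bar x-c\bar\theta+O(1)\,\bar x\bar\theta\big),$$

where $|c|\asymp1$ and $c$ has the sign of $\det A_0$.

Let $\phi,\psi$ be as in the statement. Clear the denominators in $(\phi(x)-\psi(\theta))/\phi'(x_0)$ and normalize. We obtain $A\in G$ with $|A[z]|\asymp|\phi(x)-\psi(\theta)|/|\phi'(x_0)|$ on $I^2$, and with

$$(A-A_0)[z]=O(\rho^\eta+|\bar x\bar\theta|).$$

On $g(I^2)$ this difference is $O(r^{4T})$. Hence $\|Ag-N\|\ll r^{2T}$, and (3.4) applies to $Ag$. Thus $\min_K|A[z]|\ll r^n=o(\rho)$. □

## 4. Choice of the word

We use Li's renewal theorem [9, Theorem 1.1]. Consider a random walk on $\mathrm{SL}_2(\mathbf R)$ whose finite support generates a Zariski dense subgroup. There are $C_1,C_2>0$ such that, for a unit vector $e$, a smooth function $f$ supported in $[-1,1]$, and $t\ge1$,

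$$\sum_{n\ge0}\mathbf E\,f\big(\log\|g_n\cdots g_1e\|-t\big)=C_1\int f+O\big(\exp(-C_2t)\,\|f\|\big),$$

where $\|f\|$ is a Sobolev norm.

Let $e$ be the unit vector in the direction of $(1/\gamma,1)$, and let $\Pi$ be the orthogonal projection onto $\mathbf Re$.

LEMMA 4.1. – *There is $\zeta\in(0,1/2)$ such that, for every large real $X$, some concatenation $Z(X)$ of the words $11$ and $112211$ begins and ends with $L_0$ letters $1$ and satisfies $M_{Z(X)}=X(\Pi+O(X^{-\zeta}))$.*

*Proof.* The hyperbolic matrices $M_{11}$ and $M_{112211}$ have no common eigenline, so they generate a Zariski dense group. Choose an even $\ell$ with $\gamma^{2\ell}\asymp X^{1/2}$. The renewal theorem, applied to a bump function of width $X^{-\zeta}$ with $\zeta$ small, gives a concatenation $\omega$ with $\gamma^{2\ell}\|M_\omega e\|^2=X(1+O(X^{-\zeta}))$.

Let $\tilde\omega$ be the reversal of $\omega$, and take $Z(X)=1^\ell\omega\tilde\omega1^\ell$. Its matrix is $M_1^\ell M_\omega^TM_\omega M_1^\ell$. The result follows from $M_1^\ell=\gamma^\ell(\Pi+O(\gamma^{-2\ell}))$ and $\|M_\omega\|\asymp\|M_\omega e\|$. □

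For a finite admissible word $u$, let $\phi_u(x)$ be the value of $n/q$ obtained by applying $u$ to $(x,1,1+x)$ according to (2.2). This function is constant or lies in $\mathcal M$. On $I$ we have $0<\phi_u\le2$, hence $|\phi_u'|\ll1$. For an arbitrary starting triple, the final value of $n/q$ is

$$\phi_u(p/q)-\Delta/q_{\rm final}.\tag{4.1}$$

Along letters $1$ and $2$, the influence of $p/q$ decays like $q_{\rm final}^{-2}$, but that of $\Delta$ only like $q_{\rm final}^{-1}$. The next lemma exploits this difference.

LEMMA 4.2. – *Let $R$ be large, let $u$ be admissible, and let $\psi\in\mathcal M$ satisfy*

$$\|M_u\|\le R,\qquad R^{-1}\le|\psi'|\le R\ \text{ on }I,\qquad \operatorname{dist}\big(\phi_u(K^-),\psi(K^+)\big)\le R^{-20}.\tag{4.2}$$

*Let $z$ be an admissible word with $\|M_z\|\le\log R$, either empty or beginning with $L_0$ letters $1$. Then there are words*

$$u^+=Z(Y)*Z(X)\,u'u,\qquad v=v'z\,1^{2\ell},$$

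*where $u',v'$ are concatenations of elements of $\mathcal B_0$, such that $\|M_{u^+}\|\le R^{16}$, $\|M_v\|\gg R^7$, and $\psi^+=\psi\circ M_v^T$ satisfies*

$$|\phi_{u^+}'|\asymp|(\psi^+)'|\asymp R^{-15-\zeta}\ \text{ on }I,\qquad \operatorname{dist}\big(\phi_{u^+}(K^-),\psi^+(K^+)\big)\le R^{-330}.$$

*Proof.* Let $x_1\in K^-$ and $\theta_1\in K^+$ realize the distance in (4.2). Choose $u'$ with $x_1\in M_{u'}I$ and $\|M_{u'}\|\asymp R^{10}$.

Let $v'$ consist of some initial blocks of $\theta_1$, followed by one of the two words of $\mathcal B_0\setminus\mathcal B$. These two words lead to opposite sides of $\theta_1$. We can therefore arrange that $\psi(\theta_1)-\psi$ is positive and $\asymp R^{-15}$ on $M_{v'}^TI$. Then $\|M_{v'}\|\gg R^7$ and $|(\psi\circ M_{v'}^T)'|\asymp R^{-15}$. Choose $\ell$ so that $|(\psi^+)'|\asymp R^{-15-\zeta}$.

Apply Proposition 3.1 with $\rho=R^{-320}$, with $\rho^\eta=R^{-\zeta^2/4}$, and with the sign opposite to that of $(\psi^+)'$. It provides $x_0,\theta_0,c$. Put

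$$D=\phi_u(x_1)-\psi^+(\theta_0)\asymp R^{-15}.$$

It remains to choose $X$ and $Y$. For $x\in I$, put $y=M_{Z(Y)}x$. By Lemma 4.1,

$$y=1/\gamma+O(Y^{-\zeta}),\qquad dy/dx=m(x)\,Y^{-2}\big(1+O(Y^{-\zeta})\big),$$

where $m$ is a fixed positive function. After the letter $*$ we have $(p,q,\Delta)=(1,\,4y,\,3y-1)$, up to a common factor. Hence (4.1) and Lemma 4.1 give

$$\phi_{u^+}(x)=\phi_u(x_1)+O(R^{-20})-\frac{J(y)+O(X^{-\zeta})}{Xq'},\qquad J(y)=\frac{3y-1}{4y+1/\gamma}.$$

Here $q'\asymp\|M_{u'u}\|$ is independent of $X$ and $Y$, and $R^{10}\ll q'\ll R^{11}$. The derivatives of the two error terms with respect to $y$ obey the same bounds. Both $J$ and $J'$ are positive at $1/\gamma$.

Given $Y$, put $X=J(M_{Z(Y)}x_0)/(q'D)$, so that $X\gg R^4$. Then

$$\phi_{u^+}(x_0)-\psi^+(\theta_0)=O(R^{-15-4\zeta}),\qquad \phi'_{u^+}(x_0)=-D\,\frac{J'(1/\gamma)}{J(1/\gamma)}\,\frac{m(x_0)}{Y^2}\big(1+O(Y^{-\zeta}+R^{-4\zeta})\big).$$

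Choose $Y$ so that the main term of this derivative equals $(\psi^+)'(\theta_0)/c$. Then $Y\asymp R^{\zeta/2}$, and both hypotheses of Proposition 3.1 hold. This gives the bound on the distance. Finally, $\|M_{u^+}\|\ll YXq'\asymp R^{15+\zeta/2}$. □

*Proof of Theorem 1.1.* Fix $k=N_0$, and then $L_0$ as in Lemma 2.1. Put $u_0=11(12)^k$. Choose $x^\circ\in K^-$ and $\theta^\circ\in K^+$, and put $\tau^\circ=\phi_{u_0}(x^\circ)$. The number $\tau^\circ-1$ lies in $E_2$ and is not its least element. So $\tau^\circ>(1+\sqrt3)/2$, and

$$\lambda_0:=\tau^\circ/(1+\tau^\circ)>1/\sqrt3 .$$

The value $1/2$ is taken almost everywhere. Let $1/2<\lambda<\lambda_0$ and $w=1/(1-\lambda)$, so that $1<w-1<\tau^\circ$. Define $\alpha>0$ by

$$(w-1)\Big(1+\frac{\alpha\theta^\circ}{1+\theta^\circ}\Big)=\tau^\circ .$$

Take $R_0$ large and put $R_{j+1}=R_j^{16}$. Then take $m_1$ so large that $\Lambda=\log\varrho(V_0)\ge R_0^{400}$, and put $m_2=\lfloor\alpha\Lambda/\log4\rfloor$. By Lemma 2.2, every admissible word $v$ has $\mathbf a(v)=\Lambda(1+\alpha,1)^T+O(1)$. Hence the function

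$$\Psi_v(\theta)=(w-1)\,\frac{(\theta,1)\,\mathbf a(v)}{(\theta,1)\,(\mathbf a(v)-\mathbf d)}$$

lies in $\mathcal M$, has derivative $\asymp1$ on $I$, and satisfies $\Psi_v(\theta^\circ)=\tau^\circ+O(1/\Lambda)$. Extending $v$ changes it by $O(\Lambda^{-1}e^{-c\|M_v\|})$. None of these constants depends on $R_0$ or $\Lambda$.

Start with $u_0$ and the empty word $v_0$. We maintain (4.2) for $u_j$, $\psi_j=\Psi_{v_j}\circ M_{v_j}^T$ and $R_j$. It holds for $j=0$. At stage $j$, apply Lemma 4.2, with a word $z$ specified below, and put $u_{j+1}=u^+$ and $v_{j+1}=v_jv$. Replacing $\Psi_{v_j}$ by $\Psi_{v_{j+1}}$ changes derivatives by a bounded factor. It changes values by $O(R_j^{-400})$, by the choice of $\Lambda$ if $j=0$, and because $\|M_{v_j}\|\gg R_{j-1}^7$ otherwise. So (4.2) holds at stage $j+1$.

The $v_j$ converge to an infinite admissible word. By (2.3), the functions $\psi_j$ converge uniformly on $I$ to the constant $\tau=(w-1)/(1-\delta)$. So do the $\phi_{u_j}$, by (4.2) and since their derivatives tend to zero.

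We now specify the words $z$. For each $j\ge1$, put $z_j=1^L*1^Lu_j$, where $L\ge\max(j,L_0)$ is even and is given by Lemma 2.3 for $u_j$ and $\varepsilon=1/j$. Insert $z_1,z_2,\dots$ in turn. Each $z_j$ is inserted once, at a stage after $j$ that is late enough for Lemma 4.2 to allow it. At all other stages, take $z$ empty.

The infinite word is a concatenation of pieces, each equal to $*$, $11$, $112211$, $u_0$ or an element of $\mathcal B_0$. Every piece other than $*$ begins with $11$, so an occurrence of $(12)^k$ lies within one piece. That piece must be $u_0$. The critical indices are therefore exactly the ends of the words $z_j$. Along them, $\tau_i\to\tau$ by (4.1), and $\log c_i=o(q_i)$. Proposition 2.4 gives $\hat\lambda(\xi)=1-1/w=\lambda$.

Finally, let $\xi_1,\xi_2,\dots$ be any sequence of numbers of exponent $\lambda$. Fix $w'$ with $w<w'<1+(w-1)\tau_+/\tau_-$. For each $\xi_l$ there are arbitrarily large $X$ for which (1.1) has no solution with exponent $1-1/w'$. We may delay the insertion of $z_j$ until, for each $l\le j$, one such $X\ge j$ has fallen into an interval $[Y_i,Y_{i+1}]$ with $i$ not critical. By the second assertion of Proposition 2.4, the resulting $\xi$ differs from every $\xi_l$. The numbers of exponent $\lambda$ are thus uncountable, and so are the transcendental ones among them. □

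## 5. Further remarks

Let $\hat w_2(\xi)$ be the uniform exponent for the values at $\xi$ of integer polynomials of degree at most two. Jarník's identity [8] reads $\hat w_2=1/(1-\hat\lambda)$. Theorem 1.1 therefore shows that $\hat w_2$ takes every value from $2$ to $(3+\sqrt3)/2\simeq2.366$, and slightly beyond.

Part of the interval is special to the parabola. By the dimension formula in [4], the points of the plane with a given uniform exponent $\lambda\in(5/9,1)$ form a set of Hausdorff dimension less than one. Almost every vertical translate of the parabola misses this set. For polynomial curves of higher degree, Moshchevitin [13] has recently constructed points of exponent greater than $1/2$, including $\hat\lambda\ge0.548$ for $(\xi,\xi^3)$.

The length of our interval is limited by the condition $d>1/2$ of §3, and the constant $\lambda_0$ obtained is only slightly larger than $1/\sqrt3$. We do not determine the part of the spectrum in $[\lambda_0,1/\gamma]$.
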